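# Nash flows over time can have infinitely many phases

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the fluid queueing model with one source, one sink and constant inflow, the equilibrium arrival times are affine on intervals called phases. Whether there are always finitely many phases has been open since the work of Koch and Skutella. We show that the answer is no. A six-node network with integer data has infinitely many phases in a bounded time interval, and so does every sufficiently small perturbation of it. We also determine how far finiteness can fail. Accumulation points can be nested to depth $\Theta(n)$ on $n$ nodes and no deeper, so the order types of the phases have supremum exactly $\omega^\omega$.

## 1. Introduction

An instance of the fluid queueing (Vickrey) model is a directed graph with source $s$, sink $t$, capacities $\nu_e>0$, transit times $\tau_e\ge0$ and a constant inflow rate $u>0$. As usual, every node is reachable from $s$ and can reach $t$, every directed cycle has positive transit time, and the network starts empty. Flow in excess of an arc's capacity waits in a queue.

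In a *Nash flow over time*, or equilibrium, every particle takes a quickest route. The label $\ell_v(\theta)$ is the earliest arrival time at $v$ of a particle leaving $s$ at time $\theta$. A *phase* is a maximal interval of positive length on which $\ell$ is affine. A *breakpoint* is a time $\theta>0$ with no neighbourhood on which $\ell$ is affine.

### Previous results

Koch and Skutella [1] gave the standard algorithm, which extends the equilibrium one phase at a time. Cominetti, Correa and Larré [2] proved that an extension is always possible and deduced existence. Equilibria reach a final, unbounded phase in finite time. This was proved by Cominetti, Correa and Olver [3] when the inflow is at most the network capacity, and by Olver, Sering and Vargas Koch [4] in general. The latter also proved uniqueness and continuity of the labels.

These results leave open whether the number of phases is finite, and hence whether the algorithm terminates. The question is stated, for example, in [4, §1] and [5, §6]. The best lower bound I know is $2^d$ phases on networks of size $O(d^2)$ [3].

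Answers are known in other models. Instantaneous dynamic equilibria admit a finite algorithm [6]. With tolls, an equilibrium may never reach a final phase [7, 8], which by [4] cannot happen in the original model.

### New results

**Theorem 1.** Let $N$ be the following instance, with inflow $u=253$.

| arc | $sa$ | $ab$ | $bc$ | $bd$ | $ct$ | $dt$ | $sc$ | $ad$ | $bt$ |
|---|---|---|---|---|---|---|---|---|---|
| capacity | 242 | 237 | 115 | 110 | 119 | 119 | 11 | 16 | 24 |
| transit time | 1 | 1 | 1 | 1 | 1 | 1 | 619 | 393 | 284 |

(a) The equilibrium of $N$ has infinitely many phases in $[4950,4952]$. The slope of $\ell_t$ alternates infinitely often between $253/238$ and $253/262$.

(b) Every instance on this graph whose capacities, transit times and inflow are sufficiently close to those of $N$ has infinitely many phases in a bounded interval.

Thus the Koch–Skutella algorithm need not terminate, even for generic data.

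The *gap* of an arc $e=vw$ is $y_e=\ell_w-\ell_v-\tau_e$. Let $Z(\theta)$ be the set of arcs with zero gap at time $\theta$. Let $\operatorname{rk}(\theta)$ be the number of edges in a spanning forest of $Z(\theta)$, ignoring directions. Every breakpoint has *depth* at least $0$. It has depth at least $k+1$ if it is an accumulation point of breakpoints of depth at least $k$.

**Theorem 2.** If breakpoints accumulate at $\theta$, then $\operatorname{rk}(\theta)\ge3$. In an instance with $n\ge3$ nodes, every breakpoint has depth at most $n-3$, and the phases are well-ordered with order type less than $\omega^{n-2}$.

The accumulation point in Theorem 1 has rank exactly three, so the first bound is sharp.

**Theorem 3.** For every $k\ge1$, some acyclic instance with $5k+1$ nodes and rational data has a breakpoint of depth at least $k$. Hence the supremum of the order types over all instances is $\omega^\omega$.

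### Method

The approach to Theorem 2 comes from Langlois, Onwunta and Darbon [9]. They solve the gradient inclusion of a linear or convex quadratic program exactly, piece by piece, and prove that there are finitely many pieces. Their proof uses two facts. All events that recur near an accumulation point must occur together at that point. Also, a certain speed cannot increase at a breakpoint, and for linear programs this speed depends only on the active set.

We write the equilibrium as a differential inclusion and apply the same analysis. The first fact carries over, and a logarithmic speed supplies the second up to rank two. This gives Theorem 2.

The speed inequality can fail once one arc drives two others. This situation occurs in Theorem 1, where the inclusion has constant coefficients and we solve it exactly. The solution is a finite-time spiral, like Filippov's planar relay example [10]. The view of equilibria as trajectories of a piecewise constant vector field is from [4], and measuring time at the sink is also used in [8].

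## 2. The equilibrium as a differential inclusion

An arc is *active* if $y_e\ge0$, and it has a queue if $y_e>0$. A *normalized thin flow* consists of a static $s$–$t$ flow $x$ of value $u$ on the active arcs and a vector $\lambda$ with $\lambda_s=1$ and

$$\lambda_w=\min_{e=vw\text{ active}}\rho_e\quad(w\ne s),\qquad 
\rho_e=\begin{cases}x_e/\nu_e,&y_e>0,\\ \max(\lambda_v,x_e/\nu_e),&y_e=0.\end{cases}$$

Every arc with $x_e>0$ must attain the minimum. We use the following known results.

- **(F1)** [1, 2, 4] The equilibrium labelling is the unique Lipschitz function that starts at the free-flow distances from $s$ and whose derivative is almost everywhere the vector $\lambda$ of a normalized thin flow. A solution on an initial interval is a restriction of it.
- **(F2)** [2, 4] At every time $\theta$, the active arcs are acyclic and contain a path from $s$ to each node. The right derivative of $\ell$ exists, has positive entries, and is the vector $\lambda$ of a normalized thin flow. It depends only on the signs of the gaps. The labelling continues affinely until some gap that is nonzero at $\theta$ vanishes.
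- **(F3)** [4] The labelling is eventually affine.
- **(F4)** [4] For fixed $\theta$, the vector $\ell(\theta)$ depends continuously on the capacities and transit times.

Continuity in $u$ follows from (F4), because scaling $u$ and all capacities together does not change the labels.

Let $H(y)$ equal $\{0\}$, $[0,1]$ or $\{1\}$ when $y<0$, $y=0$ or $y>0$, respectively. The next lemma lets us use any convenient clock. A dot denotes the derivative in that clock.

**Lemma 4.** Let $\ell$ be a Lipschitz curve that starts at a point of the equilibrium labelling, with all $\dot\ell_v$ bounded below by a positive constant. Suppose that at almost every time there is a static $s$–$t$ flow $x$ of value $u\dot\ell_s$ that passes through every node and satisfies

$$x_e\in\nu_e\,\dot\ell_w\,H(y_e)\qquad\text{for all }e=vw. \tag{1}$$

Then this curve, reparametrized by $\theta=\ell_s$, is part of the equilibrium labelling.

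*Proof.* Inactive arcs carry no flow, so every node other than $s$ has an active incoming arc. If $y_e>0$, then $\dot\ell_w=x_e/\nu_e$. Almost everywhere on $\{y_e=0\}$ we have $\dot y_e=0$, and so $\dot\ell_w=\dot\ell_v\ge x_e/\nu_e$. Hence $(x,\dot\ell)/\dot\ell_s$ is a normalized thin flow in which every active arc attains the minimum. Apply (F1). ∎

## 3. Proof of Theorem 1

Call $sc,ad,bt$ the *chords*, with gaps $y_1,y_2,y_3$ and flows $x_1,x_2,x_3$. Call the other six arcs the *spine*. We use the clock in which $\dot\ell_t=1$.

### 3.1 Loading

Initially the spine gaps are zero and $(y_1,y_2,y_3)=(-616,-391,-282)$. Send $115$ units along $s,a,b,c,t$ and $110$ units along $s,a,b,d,t$. Take

$$(\dot\ell_s,\dot\ell_a,\dot\ell_b,\dot\ell_c,\dot\ell_d,\dot\ell_t)=\left(\tfrac{225}{253},\tfrac{225}{242},\tfrac{225}{237},1,1,1\right).$$

The gaps of $sa,ab,bc,bd$ increase, and these arcs carry exactly $\nu_e\dot\ell_w$. The gaps of $ct,dt$ stay zero, and these arcs carry less than $119$. So (1) holds while the chord gaps are negative.

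The chord gaps grow at rates $28/253$, $17/242$ and $4/79$. After time $5566=22\cdot253=23\cdot242$, which corresponds to $\theta=4950$, we have

$$(y_1,y_2,y_3)=(0,0,-14/79).$$

At this moment the gaps of $sa,ab,bc,bd$ all exceed $100$.

### 3.2 An inclusion with constant coefficients

While all spine gaps are positive, $ct$ and $dt$ each carry $119$ units. Flow conservation and (1) on the spine then say

$$\begin{gathered}
\dot\ell_s=\frac{238+x_3}{253},\qquad
\dot\ell_a=\frac{238+x_3-x_1}{242},\qquad
\dot\ell_b=\frac{238+x_3-x_1-x_2}{237},\\
\dot\ell_c=\frac{119-x_1}{115},\qquad
\dot\ell_d=\frac{119-x_2}{110}.
\end{gathered}\tag{2}$$

The bounds $x_1\le11\dot\ell_c$, $x_2\le16\dot\ell_d$ and $x_3\le24$ become $x_i\le\bar x_i$, where

$$\bar x=\left(\tfrac{187}{18},\tfrac{272}{18},24\right).$$

Put $z=(1265y_1,\,1210y_2,\,237y_3)$. By (2), condition (1) reduces to

$$\begin{aligned}
\dot z_1&=119-11x_1-5x_3,\\
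\dot z_2&=119+5x_1-11x_2-5x_3,\qquad x_i\in\bar x_iH(z_i).\\
\dot z_3&=-1+x_1+x_2-x_3,
\end{aligned}\tag{3}$$

This has the form $\dot z\in\beta-M\partial F(z)$ with $F(z)=\sum_i\bar x_i\max(z_i,0)$. If $M$ were symmetric positive definite, (3) would be a polyhedral gradient flow, whose speed drops at each breakpoint as in [9]. Here $M_{13}$ and $M_{31}$ have opposite signs.

### 3.3 The exact solution

Write $x_i=\bar x_ih_i$. Since $11\bar x_1=11\bar x_2-5\bar x_1=2057/18$, we have $\dot z_1=\dot z_2$ whenever $h_1=h_2$. From $z=(0,0,-A)$ with $A>0$, the following four pieces solve (3).

| piece | $h$ | $\dot z_1=\dot z_2$ | $\dot z_3$ | ends when | duration |
|---|---|---|---|---|---|
| I | $(1,1,0)$ | $85/18$ | $49/2$ | $z_3=0$ | $T_1=2A/49$ |
| II | $(1,1,1)$ | $-2075/18$ | $1/2$ | $z_1=z_2=0$ | $T_2=17T_1/415$ |
| III | $(0,0,1)$ | $-1$ | $-25$ | $z_3=0$ | $T_3=T_2/50$ |
| IV | $(0,0,0)$ | $119$ | $-1$ | $z_1=z_2=0$ | $T_4=T_3/119$ |

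Indeed, inside each piece $z_i>0$ when $h_i=1$, and $z_i<0$ when $h_i=0$. The last piece ends at

$$(0,0,-T_4)=\left(0,\,0,\,-\frac{A}{3\,558\,625}\right).$$

The cycle therefore repeats forever. Its durations form a convergent geometric series, and $z\to0$.

It remains to check that the spine gaps stay positive. Loading ends with $A=42$, so the first piece I lasts $12/7$. All velocities in (2) lie in $(0.8,1.2)$. During this piece the gaps of $ct$ and $dt$ grow at rate $1/18$, to $2/21$, and the other spine gaps stay above $99$.

Thus all six spine gaps exceed $0.09$ at the end of the first piece I. All later pieces together last less than $0.08$, and gaps change at rate less than $0.4$. So no spine gap vanishes.

By Lemma 4 we have constructed the equilibrium. Its breakpoints accumulate at

$$\theta^*=4950+\frac{238(T_1+T_4)+262(T_2+T_3)}{253\,(1-1/3\,558\,625)}\approx4951.69,$$

where the $T_i$ are evaluated at $A=42$. Finally, $d\ell_t/d\theta=253/(238+x_3)$ alternates as claimed. This proves (a).

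### 3.4 Stability

Perturb the data. While the spine gaps are positive, the derivation of (3) gives

$$\dot z=f(h),\qquad h_i\in H(z_i).$$

The map $f$ is affine, and $f_1$ does not depend on $h_2$. On $[0,1]^3$ it differs from the unperturbed map by at most $\varepsilon$, where $\varepsilon$ is as small as we wish. The strict signs in the table persist. So do the inequalities

$$f_2(1,0,h_3)>0>f_2(0,1,h_3)\qquad(h_3=0,1), \tag{4}$$

which hold in (3) because $5\bar x_1>1$ and $11\bar x_2>119$.

For small $\delta>0$, define the cones

$$C_+=\{z: z_1=0,\ z_3>0,\ 0\le z_2\le\delta z_3\},\qquad C_-=-C_+.$$

We show that the solution passes from each cone to the other. All constants in $O(\cdot)$ below are absolute. By homogeneity, start at $(0,-\zeta,-1)$ with $0\le\zeta\le\delta$.

1. Use $h=(1,0,0)$ until $z_2=0$. Both $z_1$ and $z_2$ increase, by the table and (4). This takes time $O(\delta)$ and leaves $0\le z_1-z_2=O(\delta)$.
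2. Use piece I until $z_3=0$, and then piece II until $z_1$ or $z_2$ vanishes. During this step $z_1-z_2$ changes by $O(\varepsilon)$. If $z_1$ vanishes first, or both vanish together, stop. In that case $0\le z_2=O(\varepsilon)$.
3. Otherwise $z_2=0<z_1=O(\delta+\varepsilon)$. Since $f_2(1,0,1)>0>f_2(1,1,1)$, some $h_2\in(0,1)$ gives $f_2(1,h_2,1)=0$. Use this $h$. Then $z_2$ stays zero, while $z_1$ keeps falling at the same rate and vanishes after time $O(\delta+\varepsilon)$.

At the end, $z_1=0$ and $0\le z_2=O(\varepsilon)$. Both $z_3$ and the elapsed time are within $O(\delta+\varepsilon)$ of their positive values after the unperturbed pieces I and II. Choose $\delta$ small, and then $\varepsilon$ small relative to $\delta$. Then $z_3$ keeps its sign during steps 1 and 3, and the endpoint lies in $C_+$.

The passage from $C_+$ to $C_-$ is the same with all signs reversed. It uses $h=(0,1,1)$, then pieces III and IV, then if necessary $(0,h_2,0)$. The required signs again come from the table and (4).

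Each full turn multiplies $|z_3|$ by a positive factor $1/3\,558\,625+O(\delta+\varepsilon)$. So there are infinitely many turns in finite time.

To start this process, fix a departure time inside the first piece I of $N$. All nine gaps are nonzero there. By (F4), a sufficiently close instance has the same signs at that time, and its labels are within $\varepsilon$ of those of $N$. Steps 2 and 3 then lead into $C_+$.

The strict bounds $0.09$, $0.08$ and $0.4$ of §3.3 remain valid for small $\delta$ and $\varepsilon$, so the spine gaps stay positive. Lemma 4 proves (b). ∎

## 4. Proof of Theorem 2

We now use the clock $\theta$. By (F2), breakpoints cannot accumulate from the right. With (F3), this shows that the breakpoints together with $0$ form a compact well-ordered set. Its elements are the left endpoints of the phases. Every breakpoint has rank at least one, since otherwise all signs would be locally constant.

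**Lemma 5.** If breakpoints accumulate at $\bar\theta$, then $Z(\theta)\subseteq Z(\bar\theta)$ and $\operatorname{rk}(\theta)<\operatorname{rk}(\bar\theta)$ for all $\theta<\bar\theta$ close to $\bar\theta$.

*Proof.* By continuity, no gap outside $Z(\bar\theta)$ vanishes near $\bar\theta$. This gives the inclusion.

If the ranks are equal, the two arc sets have the same connected components. The vector $\ell(\bar\theta)-\ell(\theta)$ is constant on each component, because the arcs of $Z(\theta)$ have zero gap at both times. Hence $Z(\theta)=Z(\bar\theta)$. By (F2), $\ell$ is affine on $[\theta,\bar\theta]$, a contradiction. ∎

For a velocity $\lambda$ and an arc $e=vw$, put $g_e=\log(\lambda_w/\lambda_v)$. This has the sign of the derivative of $y_e$.

**Lemma 6.** Let $\theta$ be an isolated breakpoint of rank one, and let $e=vw\in Z(\theta)$. Let $\lambda^-$ and $\lambda^+$ be the velocities before and after $\theta$, and put $R_i=\lambda_i^+/\lambda_i^-$. Then $g_e^-\ne0$, the number $g_e^+$ lies between $0$ and $g_e^-$, and every $R_i$ lies between $R_v$ and $R_w$.

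*Proof.* By acyclicity, all arcs of $Z(\theta)$ go from $v$ to $w$. If $g_e^-=0$ or $g_e^-g_e^+<0$, the sign pattern just before $\theta$ recurs at or just after $\theta$. Then (F2) gives $\lambda^+=\lambda^-$, a contradiction.

For each of the two thin flows, give an arc $f=ij$ the weight $\mu_f^\pm=x_f^\pm/\lambda_j^\pm\in[0,\nu_f]$. The weight is $\nu_f$ for a positive gap and $0$ for a negative gap. So $\mu^+$ and $\mu^-$ agree outside $Z(\theta)$.

Add a return arc $ts$ of weight $u$. Let $\mu^\pm(i)$ be the total weight entering $i$. All gaps are nonzero just before $\theta$, so $\mu^-(i)>0$ for every $i$. Flow conservation reads

$$\mu^\pm(i)\,\lambda_i^\pm=\sum_{f=ij}\mu_f^\pm\lambda_j^\pm .$$

For $i\ne v$, call $j$ a *successor* of $i$ if an arc $ij$ has positive weight. Dividing the two equations shows that, for $i\ne v$,

$$R_i\,\frac{\mu^+(i)}{\mu^-(i)}\ \text{ is an average, with positive coefficients, of }R_j\text{ over the successors }j\text{ of }i. \tag{5}$$

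No nonempty set $S$ avoiding $v$ is closed under taking successors. Such a set would contain a cycle, hence the return arc, hence $s$. Every active arc with tail in $S$ has positive weight, so $S$ would contain every node.

Suppose $g_e^->0$. The arcs of $Z(\theta)$ were inactive before $\theta$, so $\mu^+(w)\ge\mu^-(w)$. At all other nodes $\mu^+(i)=\mu^-(i)$.

By (5), the set of maximizers of $R$ would be closed under successors if it avoided $v$. So $R_v$ is the maximum. Likewise, the set of minimizers must meet $\{v,w\}$, so $R_w$ is the minimum. In particular $g_e^+=g_e^-+\log(R_w/R_v)\le g_e^-$.

If $g_e^-<0$, then $\mu^+(w)\le\mu^-(w)$, and the same argument applies with maxima and minima exchanged. ∎

*Proof of Theorem 2.* Suppose that breakpoints accumulate at $\bar\theta$ and $\operatorname{rk}(\bar\theta)\le2$. By Lemma 5, the rank equals two, and all nearby earlier breakpoints have rank one and are isolated.

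Identify parallel arcs of $Z(\bar\theta)$, which have the same gap at all times. What remains is either two arcs or a triangle. Define the speed

$$\Sigma=\sum_{f\in Z(\bar\theta)}|g_f|.$$

Consider a nearby breakpoint at which $e=vw$ has zero gap. By Lemma 6, $|g_e|$ drops by exactly $\Delta=|\log(R_w/R_v)|$. Moreover,

$$\sum_{f\ne e}|g_f^+-g_f^-|\le\Delta .$$

For two arcs, this holds because all $R_i$ lie between $R_v$ and $R_w$. For a triangle with third node $i$, the sum is $|\log(R_i/R_v)|+|\log(R_w/R_i)|=\Delta$.

Hence $\Sigma$ does not increase. By (F2) it takes finitely many values, so it is constant from some time before $\bar\theta$ on. At every later breakpoint before $\bar\theta$, equality forces

$$|g_f^+|-|g_f^-|=|g_f^+-g_f^-|\qquad(f\ne e).$$

So a nonzero $g_f$ keeps its sign as long as $y_f\ne0$. A gap that leaves zero during this period can therefore never return.

However, some arc $e$ has zero gap at infinitely many of these breakpoints. Its gap is nonzero just before each of them, because $g_e^-\ne0$. This contradiction proves $\operatorname{rk}(\bar\theta)\ge3$.

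By Lemma 5 and induction, a breakpoint of depth at least $k\ge1$ has rank at least $k+2$. Ranks are at most $n-1$, so depths are at most $n-3$. Finally, a compact well-ordered subset of $\mathbb R$ is homeomorphic to an ordinal interval $[0,\alpha]$. It has a point of depth at least $k\ge1$ exactly when $\alpha\ge\omega^k$. This gives the bound on the order type. ∎

## 5. Proof of Theorem 3

We attach five-node extensions to $N$ in series. Each turn of one spiral will trigger a complete spiral in the next extension.

Use the clock in which the flow has value $1$. For a block in a series composition, call the velocity of its first node its *input* and the velocity of its last node its *output*. Condition (1) on a block depends on the other blocks only through its input.

### 5.1 The cell

A *cell* has nodes $0,\dots,5$. For $i=1,\dots,5$ it has a path arc $(i-1,i)$ with transit time $1$ and capacity $1/\alpha_i$. It also has three chords $03$, $24$ and $15$.

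Given $0<\varepsilon\le1/50$ and $\alpha_1<\alpha_2<\alpha_3$, put $\xi=1-\varepsilon$, $\alpha_4=\xi\alpha_2$ and $\alpha_5=\xi\alpha_1$. The chord capacities are

$$\nu_{03}=\frac{6\varepsilon}{\alpha_3(1-6\varepsilon)},\qquad
\nu_{24}=\frac{4\varepsilon}{\alpha_4(1-4\varepsilon(1+\xi))},\qquad
\nu_{15}=\frac{4\varepsilon\xi}{\alpha_5(1-4\varepsilon\xi)}.$$

We send flows $p$, $q$ and $\xi q$ along these chords and write $m=(1+\xi)q$. The five path arcs then carry

$$1-p,\qquad 1-p-\xi q,\qquad 1-p-m,\qquad 1-m,\qquad 1-\xi q.$$

While the path gaps are positive, $\dot\ell_i$ is $\alpha_i$ times the $i$th of these numbers. It follows that $y_{24}/\alpha_2$ and $y_{15}/\alpha_1$ have the same derivative. They will start equal, and we call their common value $Y$. Put $X=y_{03}/\alpha_3$. For input $\sigma$, condition (1) becomes

$$\begin{aligned}
\dot X&=1-p-m-\sigma/\alpha_3,&\qquad p&\in6\varepsilon(1-m)H(X),\\
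\dot Y&=p-\xi^2q-\varepsilon,& q&\in4\varepsilon H(Y).
\end{aligned}\tag{6}$$

The output is $\alpha_5(1-\xi q)$.

For $\sigma=(1-7\varepsilon)\alpha_3$, the velocities in the four quadrants are as follows.

| signs of $(X,Y)$ | $\dot X/\varepsilon$ | $\dot Y/\varepsilon$ |
|---|---|---|
| $(-,+)$ | $-1+4\varepsilon$ | $-1-4\xi^2$ |
| $(-,-)$ | $7$ | $-1$ |
| $(+,-)$ | $1$ | $5$ |
| $(+,+)$ | $-7+52\varepsilon-24\varepsilon^2$ | $1-40\varepsilon+20\varepsilon^2$ |

From $(0,Y_0)$ with $Y_0>0$, the solution visits these quadrants cyclically in the order shown. The first visit lasts less than $Y_0/(4\varepsilon)$. Each later visit lasts a positive fraction, less than $1/4$, of the previous one. So the solution reaches the origin after infinitely many turns, in time less than $Y_0/\varepsilon$.

Positivity of the last entry in the table also shows that

$$\varepsilon+\xi^2q<6\varepsilon(1-m)\qquad(0\le q\le4\varepsilon). \tag{7}$$

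### 5.2 Chains of cells

A chain of cells in series is *ready* if all chord gaps are zero and all path gaps are nonnegative. Call the first three path arcs of each cell *reservoirs*. Call positive rationals $(\sigma_0,\sigma_-,\sigma_*,\sigma_+,\kappa)$ *admissible* if

$$0.9\,\sigma_+\le\sigma_-<\sigma_*\le\sigma_+\qquad\text{and}\qquad\sigma_0\sigma_-\le\sigma_+^2 .$$

**Lemma 7.** For every admissible tuple and every $j\ge0$, there are rational capacities for a chain of $j$ cells with the following properties.

(i) For every rational $L>0$, there are rational chord transit times such that the initially empty chain, with input $\sigma_0$, is ready at time $L$. Each reservoir gap is then a fixed positive multiple of $L$.

(ii) A ready chain with constant input in $[\sigma_*,\sigma_+]$ stays ready.

(iii) Suppose a ready chain receives input $\sigma_-$ for a time $T>0$, followed by $\sigma_+$ for a time at least $\kappa T$. Then it is ready at the end, and a breakpoint of depth at least $j$ occurs in this interval.

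In (ii) and (iii) we assume that the reservoirs do not empty.

*Proof.* For $j=0$ the chain is a single node, and the change of input is the required breakpoint. Let $j\ge1$. We construct the first cell and obtain the others by induction.

*Parameters.* Define

$$\gamma=1-\varepsilon-4\varepsilon(1+\xi+\xi^2)=1-13\varepsilon+12\varepsilon^2-4\varepsilon^3,$$

$$\alpha_3=\frac{\sigma_+}{1-7\varepsilon},\qquad \eta=\gamma-\frac{\sigma_-}{\alpha_3}.$$

As a function of $\varepsilon$, the number $\eta$ is positive at $0$. At $1/50$ it is less than $0.745-0.86\cdot0.9<0$. Let $\varepsilon_0\in(0,1/50)$ be its first zero. Choose a rational $\varepsilon<\varepsilon_0$ sufficiently close to $\varepsilon_0$. Then $\eta>0$ is as small as needed, while $\varepsilon$ stays bounded away from zero. Set

$$\alpha_2=(1-\eta)\alpha_3,\qquad\alpha_1=(1-2\eta)\alpha_3 .$$

*Loading.* We have

$$\sigma_0\le\frac{\sigma_+^2}{\sigma_-}=\alpha_3\,\frac{(1-7\varepsilon)^2}{\gamma-\eta},\qquad
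\gamma-(1-7\varepsilon)^2=\varepsilon(1-37\varepsilon-4\varepsilon^2)>0 .$$

So $\sigma_0<\alpha_1$ for small $\eta$. Send all flow along the path, with velocities $(\sigma_0,\alpha_1,\alpha_2,\alpha_3,\alpha_3,\alpha_3)$. The reservoir gaps increase. The last two path gaps stay zero, and these arcs satisfy (1) because $\alpha_4,\alpha_5<\alpha_3$.

All three chord gaps increase at constant rates. Choose their transit times so that they reach zero at time $L$. The output during loading is $\sigma_0'=\alpha_3$.

*Rest.* For $\sigma\in[\sigma_*,\sigma_+]$, put

$$q=\frac{1-\varepsilon-\sigma/\alpha_3}{1+\xi+\xi^2},\qquad p=\varepsilon+\xi^2q .$$

Then $\dot X=\dot Y=0$. For small $\eta$ we have $\sigma_*>\sigma_-+\eta\alpha_3=\gamma\alpha_3$, and hence $2\varepsilon\le q<4\varepsilon$. By (7), this solves (6) with $X=Y=0$.

Put $\sigma_+'=\alpha_5$ and $\sigma_-'=\alpha_5(1-4\varepsilon\xi)$, and let $\sigma_*'$ be the output for $\sigma=\sigma_*$. Then $\sigma_*'>\sigma_-'$, and the output at rest lies in $[\sigma_*',\sigma_+']$.

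*Excitation.* For input $\sigma_-$, take $q=4\varepsilon$ and $p=\varepsilon+4\varepsilon\xi^2+\eta$. By (7) this is allowed for small $\eta$. It gives $\dot X=0$ and $\dot Y=\eta$, so after time $T$ the state is $(0,\eta T)$.

When the input changes to $\sigma_+=(1-7\varepsilon)\alpha_3$, the spiral of §5.1 returns the state to the origin. This takes time less than $\eta T/\varepsilon$, which is less than $\kappa T$ for small $\eta$. The cell then rests.

Until the spiral ends, the output is $\sigma_-'$ when $Y>0$ and $\sigma_+'$ when $Y<0$. So it consists of infinitely many pairs of intervals, each with value $\sigma_-'$ followed by value $\sigma_+'$. The ratio of the second length to the first is independent of $T$, and is the same for all pairs after the first. Let $\kappa'>0$ be a rational lower bound for these ratios.

*The last two path gaps.* After loading, their rates of change are

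$$\dot y_{34}=\alpha_3\bigl(p-\varepsilon(1-m)+O(\eta)\bigr),\qquad
\dot y_{45}=\alpha_3\bigl(\xi q+O(\eta)\bigr).$$

During rest and during the input $\sigma_-$, we have $q\ge2\varepsilon$ and $p\ge\varepsilon+\xi^2q$. Both rates are then bounded below by a positive constant as $\eta\to0$. The subsequent spiral changes these gaps by only $O(\eta T)$. So they stay positive, which justifies the use of (6).

*Induction.* The primed tuple is admissible for small $\eta$, because

$$\frac{\sigma_-'}{\sigma_+'}=1-4\varepsilon\xi>0.9,\qquad
\frac{\sigma_0'\sigma_-'}{(\sigma_+')^2}=\frac{1-4\varepsilon\xi}{\xi(1-2\eta)}<1 .$$

Attach the chain of $j-1$ cells for this tuple. Properties (i) and (ii) follow from loading and rest.

For (iii), apply the induction hypothesis to each pair of output intervals in turn. Each pair leaves the attached chain ready and contains a breakpoint of depth at least $j-1$. These breakpoints accumulate at the end of the first cell's spiral, which therefore has depth at least $j$. All velocities are bounded, so the whole chain is ready at that time by continuity. It stays ready by (ii). ∎

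### 5.3 Completing the construction

In the present clock, $N$ has output $1/225$ during loading, which lasts $L=225\cdot5566$. Its output is then $1/238$ in pieces I and IV, and $1/262$ in pieces II and III. Take

$$\sigma_0=\tfrac1{225},\qquad\sigma_-=\tfrac1{262},\qquad\sigma_*=\sigma_+=\tfrac1{238}.$$

Let $\kappa$ be the length of piece IV and the next piece I, divided by the length of the preceding pieces II and III. This is a positive rational independent of $A$. The tuple is admissible, since $238/262>0.9$ and $238^2<225\cdot262$.

Attach the chain of $k-1$ cells from Lemma 7 at the sink of $N$. The resulting network is acyclic and has $6+5(k-1)=5k+1$ nodes. Replace the transit time of $bt$ by

$$\tau_{bt}=2+\frac{22264}{79}+\frac{A}{237},$$

where $0<A\le42$ is rational. Loading is unchanged, and the spiral of $N$ now starts at $(0,0,-A)$. The estimates of §3.3 for $ct$ and $dt$ scale with $A$, so that solution remains valid.

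The spiral's total duration is proportional to $A$. The reservoir gaps at time $L$ and the velocity bounds do not depend on $A$. Hence, for small $A$, no reservoir empties before the spiral ends.

By Lemma 7(i) and (ii), the chain is ready at the end of the first piece I. By (iii), every subsequent sequence II, III, IV, I contains a breakpoint of depth at least $k-1$. These accumulate at a breakpoint of depth at least $k$.

The constructed curve satisfies the hypotheses of Lemma 4, so it is the equilibrium. Its phases have order type greater than $\omega^k$. Together with Theorem 2, this shows that the supremum of the order types is $\omega^\omega$. ∎
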